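\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Hull}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Hdim}{\dim_{\mathrm H}}

\begin{document}

\title[Multiple points of Cannon-Thurston maps]{Multiple points of Cannon-Thurston maps:\\
a uniform gap in Hausdorff dimension}
\author{Claude}
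\date{Autonomous unpublished manuscript}

\begin{abstract}
The limit set of a Kleinian surface group is the image of a circle under the Cannon-Thurston map. We prove that the points with more than one preimage form a set of Hausdorff dimension at most $2-\delta$, where $\delta>0$ depends only on the topology of the surface. It follows that the cut points of the connected limit set of any finitely generated Kleinian group form a set of dimension less than $2$. This removes the injectivity radius hypothesis from a theorem of Bowditch, and makes its conclusion uniform.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a connected orientable surface of finite type with $\chi(S)<0$, and let $\rho:\pi_1(S)\to\PSL(2,\CC)$ be a \textit{Kleinian surface group}, that is, a discrete faithful representation sending peripheral elements to parabolic ones. By a theorem of Mj \cite{Mj1,Mj3}, which extends the work of Cannon and Thurston \cite{CT} on surface bundles, there is a continuous equivariant map $\kappa$ from the circle at infinity, $S^1$, of the universal cover $\tilde S$ onto the limit set of $\rho$. We call $z\in\hat\CC$ a \textit{multiple point} if $\kappa^{-1}(z)$ has at least two elements, and we write $Z(\rho)$ for the set of multiple points.

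If $\rho$ is singly degenerate, then its limit set is a dendrite, which has Hausdorff dimension $2$ by Bishop and Jones \cite{BJ}. All cut points of the dendrite lie in $Z(\rho)$. Bowditch \cite{Bowditch} proved that the set of cut points has dimension less than $2$, provided that $S$ is closed and the quotient $3$-manifold has positive injectivity radius.

If $\rho$ is the fiber group of a hyperbolic surface bundle, then $\kappa$ fills the sphere, and $Z(\rho)$ is made of fractal arcs. For punctured-torus bundles these include the edges of the tessellations of Cannon and Dicks \cite{CD}; Dicks and Porti \cite{DP} estimated the dimension in the simplest example. For closed bundles they form the zippers of Calegari and Loukidou \cite{CL}, who bound the dimension by $2K/(K+1)$ for a quasiconformal constant $K$ depending on the example. They point out, with numerical evidence, that $K$ can tend to infinity while the dimension stays away from $2$ \cite[Example 6.18]{CL}.

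These results leave two problems. Is the dimension less than $2$ when there are arbitrarily short closed geodesics? And can it approach $2$ as the group varies and $S$ stays fixed? We settle both. Theorem \ref{thm.main} provides $\delta=\delta(S)>0$ such that
\[
\Hdim Z(\rho)\le 2-\delta
\]
for every Kleinian surface group $\rho$, with punctures and accidental parabolics allowed. Hence Bowditch's conclusion holds for every finitely generated Kleinian group with connected limit set. For torsion-free groups the gap depends only on the number of generators (Corollary \ref{cor.cut}). Likewise, a single number less than $2$ bounds the dimension of the tile boundaries for all monodromies of a given fiber (Corollary \ref{cor.tiles}).

The estimates are proved for quasi-Fuchsian groups and then passed to the limit. We sweep the convex core by Lipschitz surfaces, in the manner of Thurston and Canary \cite{Canary}, and follow the center of a fixed ideal triangle, much as Mosher \cite{Mosher} does for group extensions. The key fact is that the thick part of the convex core has uniformly polynomial growth. This forces a geodesic joining two positions of the center to return to each thick ball only a bounded number of times (Theorem \ref{thm.recurrence}). Rays to multiple points are limits of such geodesics, and the bound on returns costs a definite amount of dimension.

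Section \ref{sec.groups} collects the facts that we need about Kleinian groups. In Section \ref{sec.graphs}, we bound the growth of a graph which can be swept through small cuts. In Section \ref{sec.sweepouts}, we construct the sweepouts and deduce polynomial growth. Section \ref{sec.tracks} proves the bound on returns, and Section \ref{sec.squares} converts it into a covering estimate. The main theorem and its corollaries are stated and proved in Section \ref{sec.main}.

\section{Kleinian surface groups and their thin parts}
\label{sec.groups}

Let $\rho$ be a Kleinian surface group. Only finitely many simple closed curves on $S$ are parabolic for $\rho$. Each degenerate end of the quotient manifold, relative to its cusps, has an \textit{ending lamination}. This is a compact minimal geodesic lamination on $S$ which supports a transverse measure and is not a closed curve. We use the following two theorems.

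\begin{theorem}[Mj \cite{Mj1,Mj2,Mj3}; see {\cite[Section 2.3]{MO}}]
\label{thm.Mj}
The Cannon-Thurston map $\kappa$ exists. Every multiple point is either a parabolic fixed point, or is of the form $\kappa(\xi)=\kappa(\xi')$, where $\xi,\xi'$ are the endpoints of a lift to $\tilde S$ of a leaf of an ending lamination.
\end{theorem}

\begin{theorem}[Brock-Canary-Minsky \cite{BCM}]
\label{thm.density}
Every Kleinian surface group is an algebraic limit of quasi-Fuchsian representations.
\end{theorem}

Put $\Gamma=\rho(\pi_1(S))$, and identify $\Gamma$ with $\pi_1(S)$. Fix a Margulis constant $\mu$. The \textit{thin set} consists of the points of $\HH^3$ moved less than $\mu$ by some nontrivial element of $\Gamma$. Each of its components is an open horoball or a \textit{tube}, the open $R$-neighborhood of a geodesic for some \textit{radius} $R$, and has abelian stabilizer. The \textit{depth} $\dep(x)$ of $x\in\HH^3$ is its distance from the complement of the thin set.

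\begin{convention}
A quantity is \textit{bounded} if it has an upper bound depending only on $S$ and on the numerical parameters in the statement at hand. Such bounds never depend on $\rho$.
\end{convention}

\begin{definition}
Let $h\ge2$. A point of $\HH^3$ is \textit{$h$-thick} if it lies in no horoball of the thin set and in no tube of radius at least $h$. Such a point has depth at most $h$.
\end{definition}

\begin{lemma}
\label{lem.thin}
{\normalfont(1)} If $\dep(x)\le H$, then the number of elements of $\Gamma$ moving $x$ at most $r$ is bounded in terms of $H$ and $r$. Moreover, every nontrivial element moves $x$ at least $\epsilon(H)$, where $\epsilon(H)>0$ depends only on $H$.

{\normalfont(2)} If $\dep(y)\le h-1$, then every complete geodesic through $y$ contains an $h$-thick point within distance $h$ of $y$.

{\normalfont(3)} For each $L$ there is $L'$ with the following property. If two noncommuting elements of $\Gamma$ move $x$ at most $L$, then some loxodromic element of $\Gamma$ has translation length in $[1,L']$ and has its axis within distance $L'$ of $x$.
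\end{lemma}

\begin{proof}
(1) Some point within distance $H$ of $x$ has a $\mu$-separated orbit, so the first assertion follows by comparing volumes. Let $n$ be the resulting bound for $r=1$. Since $\Gamma$ is torsion-free, considering $1,\gamma,\dots,\gamma^n$ shows that $\epsilon(H)=1/n$ will do.

(2) We may assume that $y$ lies in a component $T$ which is a horoball or a tube of radius $R\ge h$. In the hyperboloid model, $T=\{\phi<1\}$ for a seminorm $\phi$ on $\RR^{3,1}$. For a horoball, $\phi=|\langle\cdot,v\rangle|$ with $v$ light-like, and $\phi(y)\ge e^{1-h}$. For a tube, $\phi=\sinh r/\sinh R$, where $r$ is the distance to the axis, and
\[
\phi(y)\ge\frac{\sinh(R-h+1)}{\sinh R}\ge\frac{\sinh1}{\sinh h}.
\]
In both cases $\phi(y)\cosh h\ge1$. The two points $y_\pm$ of the geodesic at distance $h$ from $y$ satisfy $y_++y_-=(2\cosh h)y$. So one of them has $\phi\ge1$, and the geodesic meets $\partial T$ within distance $h$ of $y$. Points of $\partial T$ are outside the thin set.

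(3) The two elements generate a nonelementary discrete group. An algebraic limit of nonelementary discrete two-generator groups is nonelementary and discrete \cite{JK}. Hence the pairs in $\PSL(2,\CC)$ which generate such a group and move $x$ at most $L$ form a compact set. For each pair, some word in it has translation length greater than $1$. The same word serves for all nearby pairs, with nearby axis and translation length. Now take a finite subcover.
\end{proof}

All hyperbolic metrics on $S$ are assumed to be complete and of finite area.

\begin{lemma}
\label{lem.dense}
Given $\epsilon,\theta>0$, there is $L=L(S,\epsilon,\theta)\ge1$ with the following property. Let $\sigma$ be a hyperbolic metric on $S$, and let $y\in(\tilde S,\sigma)$ be moved at least $\epsilon$ by every nontrivial element of $\pi_1(S)$. Then every arc of $S^1$ subtending an angle $\theta$ at $y$ contains a fixed point of a hyperbolic element which moves $y$ at most $L$.
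\end{lemma}

\begin{proof}
Otherwise take counterexamples with $L\to\infty$, and place $y$ at the center of the disk model. After passing to a subsequence, the arcs converge and the Fuchsian groups converge geometrically to a discrete group \cite[Section 3.1]{CEG}. This group has coarea at most $2\pi|\chi(S)|$, so one of its hyperbolic elements has a fixed point in the interior of the limit arc. The elements approximating it give a contradiction.
\end{proof}

\section{Sweeps of finite graphs}
\label{sec.graphs}

\begin{definition}
A \textit{$k$-sweep} of a finite graph is a sequence $A_0,\dots,A_m$ of sets of vertices such that $A_0$ is empty, $A_m$ is the whole vertex set, consecutive sets differ in at most one vertex, and at most $k$ edges join each $A_i$ to its complement.
\end{definition}

The sets need not increase. A $k$-sweep restricts to a $k$-sweep of any subgraph. The first step of the next proof is the three-branch argument from graph searching, due to Parsons \cite{Parsons}.

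\begin{proposition}
\label{prop.graph}
If a finite graph of valence at most $\nu$ has a $k$-sweep, then each of its balls of radius $r$ has at most $n_k:=((2r+1)(\nu+1))^k$ vertices.
\end{proposition}

\begin{proof}
Let $T$ be a tree with a $k$-sweep $A_0,\dots,A_m$, where $k\ge1$. Let $v$ be a vertex, and let $B_1,B_2,B_3$ be distinct components of $T-v$. We claim that some $B_l$ has a $(k-1)$-sweep. Call $i$ \textit{critical} if $i\in\{0,m\}$, or if $k$ of the edges leaving $A_i$ lie in a single $B_l$. At a critical index, at least two of the $B_l$ lie entirely on the same side of $A_i$ as $v$. Take consecutive critical indices $i<i'$ with $v\notin A_i$ and $v\in A_{i'}$. Some $B_l$ is then disjoint from $A_i$ and contained in $A_{i'}$, and $A_i,\dots,A_{i'}$ restricts to a $(k-1)$-sweep of it. This proves the claim.

A ball of radius $r$ is spanned by a rooted tree of height at most $r$. We bound the size of such trees $T$ by induction on $k$. A connected graph with a $0$-sweep has only one vertex. For $k\ge1$, call a vertex $u$ \textit{heavy} if the tree $T_u$ formed by $u$ and its descendants has no $(k-1)$-sweep. The parent of a heavy vertex is heavy, and by induction we may assume that the root is heavy.

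If three heavy vertices had no heavy children, their trees $T_u$ would lie in three distinct components of $T-v$, where $v$ is the median of the three vertices. This contradicts the claim. Thus the heavy vertices lie on two paths from the root, and there are at most $2r+1$ of them. Every other vertex lies in $T_u$ for some nonheavy child $u$ of a heavy vertex. Hence $T$ has at most $(2r+1)(1+\nu n_{k-1})\le n_k$ vertices.
\end{proof}

\section{Sweepouts of the convex core}
\label{sec.sweepouts}

\begin{convention}
In Sections \ref{sec.sweepouts}--\ref{sec.squares}, $\rho$ is quasi-Fuchsian and not Fuchsian. We write $N=\HH^3/\Gamma$, $\Hull$ for the convex hull of the limit set, and $C=\Hull/\Gamma$ for the convex core.
\end{convention}

A \textit{Lipschitz surface} is a pair $(\sigma,f)$, where $\sigma$ is a hyperbolic metric on $S$ and $f:(\tilde S,\sigma)\to\Hull$ is an equivariant $2$-Lipschitz map. The induced map $S\to C$ is also denoted by $f$. Lemma \ref{lem.thin}(1) gives
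\begin{equation}
\label{eq.thick}
\dep(f(y))\le H\quad\Longrightarrow\quad d_\sigma(y,\gamma y)\ge\epsilon(H)/2\quad\text{for all }\gamma\ne1.
\end{equation}

We call $(\sigma,f)$ \textit{pleated} if $f$ is $1$-Lipschitz and maps the leaves and complementary triangles of some maximal geodesic lamination isometrically onto the geodesics and ideal triangles with the corresponding endpoints. It then \textit{realizes} that lamination and its sublaminations. In a quasi-Fuchsian manifold, every compact geodesic lamination is realized. Moreover, every sequence of pleated surfaces has a subsequence whose metrics converge in $\Teich(S)$ to the metric of a pleated surface realizing the limit of their laminations. See \cite[Sections 5.2 and 5.3]{CEG}, and \cite[Appendix A]{FS} for the cusped case.

Let $\DD\subset\Teich(S)$ be the set of classes of metrics $\sigma$ admitting an equivariant map $(\tilde S,\sigma)\to\HH^3$ with Lipschitz constant less than $2$. It is open, and it contains the metric of every pleated surface.

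\begin{lemma}
\label{lem.connected}
There is a path component $\DD_0$ of $\DD$ such that every compactly supported measured lamination has its support realized by a pleated surface with metric in $\DD_0$.
\end{lemma}

\begin{proof}
If $S$ is closed, then $\DD$ is homeomorphic to $\Teich(S)$ by a theorem of Tholozan \cite[Theorem 1 and Corollary 3]{Tholozan}, and we take $\DD_0=\DD$.

Suppose that $S$ has punctures. To each cusp $p$ of $\tilde S$ assign, equivariantly, a future light-like vector $v_p\in\RR^{3,1}$ pointing to $\kappa(p)$. An ideal arc $pq$ then has the $\lambda$-length $\sqrt{-\langle v_p,v_q\rangle}$. For an ideal triangulation $\Delta$ of $S$, the $\lambda$-lengths of the edges are the Penner coordinates \cite{Penner} of a decorated hyperbolic metric $\sigma(\Delta)$. This is the metric of the pleated surface realizing $\Delta$, which is linear on each triangle in the hyperboloid model.

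Let $\Delta'$ be obtained from $\Delta$ by exchanging the diagonals of a quadrilateral $W\subset\tilde S$. Denote the $\lambda$-lengths of its sides, in cyclic order, by $a_1,\dots,a_4$, and those of the old and new diagonals by $e$ and $e'$. Ptolemy's inequality gives $ee'\le a_1a_3+a_2a_4$. For
\[
e\le s\le (a_1a_3+a_2a_4)/e',
\]
let $\sigma_s$ be obtained from $\sigma(\Delta)$ by replacing the coordinate $e$ with $s$. The other diagonal then has $\lambda$-length $(a_1a_3+a_2a_4)/s\ge e'$, and $\sigma_s$ runs from $\sigma(\Delta)$ to $\sigma(\Delta')$.

Map the sides of $W$, and the triangles outside the translates of $W$, linearly as before. Points $x,y\in\partial W$ are nonnegative combinations of the four vertex vectors, and $\cosh d(x,y)=-\langle x,y\rangle$. None of the six $\lambda$-lengths is smaller in $\sigma_s$ than in $\HH^3$, so the map is $1$-Lipschitz on $\partial W$. It has a $1$-Lipschitz extension over $W$ by the Kirszbraun-Valentine theorem \cite{Valentine}, and we extend it equivariantly. Thus $\sigma_s\in\DD$.

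Any two ideal triangulations are connected by such exchanges \cite{Hatcher}, so all the $\sigma(\Delta)$ lie in one path component $\DD_0$. It is closed in $\DD$. The images of $\Delta$ under powers of the Dehn twist about a simple closed geodesic converge to a lamination containing that geodesic. So the geodesic is realized with metric in $\DD_0$. A measured lamination is a limit of weighted simple closed curves, and any Hausdorff limit of these curves contains its support. A second passage to the limit completes the proof.
\end{proof}

\begin{definition}
A \textit{sweepout} is a family of Lipschitz surfaces $(\sigma_t,f_t)$, $t\in[0,1]$, satisfying the following conditions.
\begin{enumerate}
\item The point $f_t(y)$ is continuous in $(t,y)$, and the identity map $(S,\sigma_s)\to(S,\sigma_t)$ is bi-Lipschitz, with constant tending to $1$ as $s\to t$.
\item The images of $f_0$ and $f_1$ lie in the lower and upper boundary components of $C$, respectively.
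\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop.sweepout}
Given two simple closed geodesics on $S$, there is a sweepout which includes a pleated surface realizing the first and a pleated surface realizing the second.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem.connected} to the two curves and to the two bending laminations of $\partial C$. A pleated surface realizing a bending lamination maps into the corresponding component of $\partial C$, because the endpoints of each of its leaves and triangles span a subset of a face or a bending line of $\Hull$.

Join the four metrics by a piecewise smooth path in $\DD_0$, from the lower boundary to the upper one, and represent it by metrics $\sigma_t$ satisfying the bi-Lipschitz condition. For each $t$, there is an equivariant map which is $2$-Lipschitz for all $\sigma_s$ with $s$ near $t$. Composing with the nearest point retraction, we may assume that it takes values in $\Hull$. Hence, for a fine partition $0=t_0<\dots<t_n=1$ containing the four special times, there are such maps $f_{t_j}$ which are $2$-Lipschitz throughout $[t_{j-1},t_{j+1}]$ and are the chosen pleated maps at the special times. Interpolate between consecutive maps along geodesics at constant speed. Convexity of the distance function shows that the intermediate maps are $2$-Lipschitz.
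\end{proof}

A sweepout defines a proper map $S\times[0,1]\to N$, because short loops about the punctures have short images. For $p\in C-f_t(S)$, let $s_t(p)\in\ZZ/2$ be the intersection number of $f_t$ with a path from $p$ to the region above $C$. This is independent of the path, since every loop in $N$ can be homotoped off $C$. It is locally constant in $(t,p)$. Each $f_t$ is properly homotopic to a level surface of $N\cong S\times\RR$, so condition (2) gives $s_0=0$ and $s_1=1$. In particular,
\begin{equation}
\label{eq.filling}
\text{every point of $\Hull$ lies on a Lipschitz surface.}
\end{equation}

\begin{definition}
For $h\ge2$, choose a maximal $1$-separated subset of the image in $C$ of the $h$-thick points of $\Hull$. Let $G_h$ be the graph on this set in which two vertices are adjacent when their distance in $N$ is at most $h+3$.
\end{definition}

The graph $G_h$ is finite, since $C$ is compact outside its cusps. Lifting the neighbors of a vertex to a ball in $\HH^3$ shows that its valence has a bound $\nu$ depending only on $h$.

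\begin{proposition}
\label{prop.growth}
There is a polynomial $P$, depending only on $S$ and $h$, such that every ball of radius $j$ in $G_h$ has at most $P(j)$ vertices.
\end{proposition}

\begin{proof}
Take a sweepout, and let $X_t$ be the set of vertices within distance $h+3$ of $f_t(S)$. If $f_t(y)$ is that close to a vertex, then its depth is at most $2h+3$. By \eqref{eq.thick} and the area bound for $\sigma_t$, the set of such $y\in S$ is covered by a bounded number of unit balls. Their images lie in balls of radius $2$, so $|X_t|\le k_0$ with $k_0$ bounded.

Let $A(t)$ consist of the vertices $v\notin X_t$ with $s_t(v)=1$. A path of length at most $h+3$ starting at such a vertex misses $f_t(S)$. Hence every edge leaving $A(t)$ ends in $X_t$. For $t'$ close to $t$, the symmetric difference of $A(t)$ and $A(t')$ lies in $X_t\cup X_{t'}$. Also, $A(0)$ is empty and $A(1)$ is the complement of $X_1$. We can therefore pass from $A(0)$ to $A(1)$ through finitely many sets $A(t)$, and then to the whole vertex set, changing at most $2k_0$ vertices at each step. Making these changes one at a time gives a $3\nu k_0$-sweep. Now apply Proposition \ref{prop.graph}.
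\end{proof}

\section{The track of a triple}
\label{sec.tracks}

For an ordered triple $\tau$ of distinct points of $S^1$, let $c_\sigma(\tau)$ be the center of the ideal triangle that it spans in $(\tilde S,\sigma)$. The center is at distance $\log\sqrt3<1$ from each side.

\begin{definition}
The \textit{track} of $\tau$ along a sweepout is the image $V\subset\Hull$ of the continuous path $t\mapsto f_t(c_{\sigma_t}(\tau))$. A \textit{central segment} is a geodesic segment in $\HH^3$ joining two points of the same track, for some triple and some sweepout.
\end{definition}

We first bound the returns of a track, and then show that central segments stay close to their tracks in the thick part.

\begin{lemma}
\label{lem.track}
Let $V$ be a track, and suppose $\dep(x)\le H$. Then the number of $\gamma\in\Gamma$ with $d(\gamma x,V)\le H$ is bounded in terms of $S$ and $H$.
\end{lemma}

\begin{proof}
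Fix $\theta>0$ so small that moving each vertex of an ideal triangle through an angle at most $\theta$, as seen from its center, moves the center at most $1$. Let $L=L(S,\epsilon(2H)/2,\theta)$ be given by Lemma \ref{lem.dense}, and put
\[
F=\{g\in\Gamma\mid d(x,gx)\le 2L+2H\}.
\]
By Lemma \ref{lem.thin}(1), $|F|$ is bounded.

Let $\tau$ be the triple defining $V$. For each $\gamma$ to be counted, there is a Lipschitz surface $(\sigma,f)$ for which $y=c_\sigma(\gamma^{-1}\tau)$ satisfies $d(f(y),x)\le H$. Every element moving $y$ at most $L$ belongs to $F$. The fixed points on $S^1$ of the nontrivial elements of $F$ cut $S^1$ into at most $2|F|$ closed arcs. These arcs do not depend on $\gamma$. By \eqref{eq.thick} and Lemma \ref{lem.dense}, each subtends an angle at most $\theta$ at $y$.

Suppose that the entries of $\gamma'^{-1}\tau$ lie in the same arcs as the corresponding entries of $\gamma^{-1}\tau$. Then the point $c_\sigma(\gamma'^{-1}\tau)=\gamma'^{-1}\gamma y$ is within distance $1$ of $y$, so $\gamma'^{-1}\gamma\in F$. Thus each triple of arcs accounts for at most $|F|$ elements, and the total is at most $8|F|^4$.
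\end{proof}

The next proof is a weighted form of the usual bisection argument for the divergence of geodesics. Weights of this kind go back to Floyd \cite{Floyd}; compare the treatment of polynomially distorted paths in relatively hyperbolic groups by Gerasimov and Potyagailo \cite{GP}.

\begin{proposition}
\label{prop.shadow}
For $h\ge2$ there is $R_0=R_0(S,h)$ such that, if $p,q$ lie on a track $V$, then every $h$-thick point $x\in[p,q]$ satisfies $d(x,V)\le R_0$.
\end{proposition}

\begin{proof}
Choose a shortest sequence $p=v_0,\dots,v_n=q$ in $V$ with $d(v_i,v_{i+1})\le1$. Nonconsecutive terms are more than $1$ apart, so a ball of radius $h+4$ contains a bounded number of terms. By Lemma \ref{lem.track}, there is therefore a bounded $M$ such that at most $M$ terms project to within distance $h+4$ of any given vertex of $G_h$.

Call a point \textit{$j$-reachable} if it is the last term of a sequence $x=x_0,\dots,x_j$ of $h$-thick points of $\Hull$ with steps of length at most $h+1$. Each term projects to within distance $1$ of a vertex of $G_h$, and the vertices so obtained for consecutive terms are equal or adjacent. Let $I_j$ be the set of indices $i$ for which $v_i$ is within distance $h+3$ of a $j$-reachable point. Proposition \ref{prop.growth} gives $|I_j|\le MP(j)$.

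Choose $j_0$ with $\sum_{j>j_0}MP(j)2^{-j}<1$, and put $R_0=(h+1)j_0+h+3$. Suppose that $d(x,V)>R_0$. Then $I_j$ is empty for $j\le j_0$. Give the index $i$ the weight
\[
w(i)=\sum_{j\,:\,i\in I_j}2^{-j}.
\]
The total weight is less than $1$. We construct, for every $j\ge0$, indices $l_j,r_j$ and a point $x_j$ such that
\begin{enumerate}
\item[(i)] $r_j-l_j\ge2$, and this difference strictly decreases with $j$;
\item[(ii)] $x_j$ is $j$-reachable and lies on $[v_{l_j},v_{r_j}]$;
\item[(iii)] the indices strictly between $l_j$ and $r_j$ have total weight less than $2^{-j}$.
\end{enumerate}
Since (i) cannot hold for all $j$, this will be a contradiction.

Start with $(l_0,r_0,x_0)=(0,n,x)$; here $n\ge2$ because $d(p,q)>1$. Suppose that stage $j$ has been reached. By (iii), no index strictly between $l_j$ and $r_j$ belongs to $I_j$. Since there is at least one such index,
\[
d(x_j,v_i)>h+2\qquad(l_j\le i\le r_j).
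\]
Choose $c$ strictly between $l_j$ and $r_j$ so that each of the open intervals $(l_j,c)$ and $(c,r_j)$ carries at most half the weight of $(l_j,r_j)$.

Triangles in $\HH^3$ are $1$-slim, so one of the sides $[v_{l_j},v_c]$, $[v_c,v_{r_j}]$ contains a point $y$ with $d(x_j,y)\le1$. Let $l_{j+1}<r_{j+1}$ be the indices of the ends of that side. The point $y$ is more than $h+1$ from both ends. If $y$ is not $h$-thick, then it lies in a thin component not containing $x_j$, and so $\dep(y)\le1$. In either case, Lemma \ref{lem.thin}(2) shows that the side contains an $h$-thick point $x_{j+1}$ within distance $h$ of $y$. This point is $(j+1)$-reachable. The side has length greater than $1$, so $r_{j+1}-l_{j+1}\ge2$. Thus (i)--(iii) hold at stage $j+1$.
\end{proof}

\begin{theorem}
\label{thm.recurrence}
For each $H\ge0$ there is $K=K(S,H)$ such that, if $\dep(x)\le H$, then every central segment comes within distance $H$ of at most $K$ points of the orbit $\Gamma x$.
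\end{theorem}

\begin{proof}
Let the segment have its ends on the track $V$, and put $h=2H+2$. If a point $y$ of the segment is within distance $H$ of $\gamma x$, then $\dep(y)\le h-1$. By Lemma \ref{lem.thin}(2), the segment has an endpoint or an $h$-thick point within distance $h$ of $y$. Proposition \ref{prop.shadow} gives $d(\gamma x,V)\le H+h+R_0$. Now apply Lemma \ref{lem.track} with this larger constant.
\end{proof}

\section{Counting squares}
\label{sec.squares}

We work in the upper half-space $\HH^3=\CC\times\RR_+$. Let $b$ be a large multiple of $3$, to be fixed in Lemma \ref{lem.drift}. A \textit{square} is a closed square of one of the grids $b^{-n}(\ZZ+i\ZZ)$, $n\ge0$. For a square $Q$ of side $\ell(Q)$, let $x_Q$ be the point at height $\ell(Q)$ above its center. The \textit{descendants of generation $m$} of $Q$ are its $b^{2m}$ subsquares of side $b^{-m}\ell(Q)$.

Put $\Psi(Q)=\exp(\dep(x_Q))$. The following inequality, of the type introduced by Eskin, Margulis and Mozes \cite{EMM}, controls the time spent in the thin set.

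\begin{lemma}
\label{lem.drift}
There are absolute constants $b$ and $B\ge1$ such that, for all $Q$ and $m$, the average of $\Psi$ over the descendants of $Q$ of generation $m$ is at most $2^{-m}\Psi(Q)+2B$.
\end{lemma}

\begin{proof}
By iteration, it suffices to obtain the bound $\Psi(Q)/2+B$ for the first generation. Normalize so that $x_Q=(0,1)$. A descendant $Q'$ of the first generation has $x_{Q'}=(z,1/b)$ with $|z|<1$, so $d(x_Q,x_{Q'})\le1+\log b$. If $\dep(x_Q)\le1+\log b$, then $\Psi(Q')\le(eb)^2=:B$.

Otherwise all the $x_{Q'}$ lie in the thin component $T$ containing $x_Q$. Put
\[
u_p(z,t)=\frac{t}{|z-p|^2+t^2},\qquad u_\infty(z,t)=t,\qquad U_p(Q')=\frac{u_p(x_{Q'})}{u_p(x_Q)}.
\]
If $T$ is a horoball at $p$, then $\Psi(Q')/\Psi(Q)=U_p(Q')$. If $T$ is a tube about the geodesic $pq$, and $r$ is the distance to this geodesic, then on $T$ the function $\exp(\dep)$ is proportional to $e^{-r}$, while $1/\cosh r$ is proportional to $\sqrt{u_pu_q}$. Hence
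\[
\Psi(Q')/\Psi(Q)\le2\sqrt{U_p(Q')U_q(Q')}\le U_p(Q')+U_q(Q').
\]
It remains to make the average of $U_p$ at most $1/4$ for every $p\in\hat\CC$. If $|p|\ge2$, then $U_p\le5/b$. If $|p|<2$, then $U_p(Q')\le5b/(1+|bz-bp|^2)$, where $bz$ runs over $b^2$ points of a translate of $\ZZ+i\ZZ$. The average is then $O((\log b)/b)$, uniformly in $p$. So any large $b$ will do.
\end{proof}

\begin{definition}
Fix a square $Q_0$. A square $Q\subset Q_0$ is \textit{active} if, for some $z\in Q$, some central segment passes within distance $1$ of every point $(z,t)$ with $\ell(Q)\le t\le\ell(Q_0)$.
\end{definition}

All descendants of an inactive square are inactive.

\begin{lemma}
\label{lem.hole}
There is $m=m(S)\ge1$ such that every square $Q\subset Q_0$ with $\Psi(Q)\le8B$ has an inactive descendant of generation $m$.
\end{lemma}

\begin{proof}
We shall choose $m>m_1\ge3$. By Lemma \ref{lem.drift}, the average of $\Psi$ over generation $m_1$ is at most $3B$. So some square $Q_1$ of this generation lies in the middle ninth of $Q$ and has $\Psi(Q_1)\le27B$. If $Q_1$ is inactive, we are done. Otherwise $x_{Q_1}$ is within distance $2$ of a point $x\in\Hull$, and $\dep(x)\le H_0:=2+\log(27B)$.

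By \eqref{eq.filling}, $x=f(y)$ for some Lipschitz surface $(\sigma,f)$. By \eqref{eq.thick} and Lemma \ref{lem.dense} with $\theta=1$, two noncommuting elements move $y$, and hence $x$, a bounded distance. Lemma \ref{lem.thin}(3) then gives $\gamma\in\Gamma$ with translation length in $[1,L']$ whose axis passes within distance $L'$ of $x$. Here $L'$ depends only on $S$, and not on $m_1$.

The axis contains a point $(z',t')$ within distance $L'+2$ of $x_{Q_1}$, and one of its endpoints $\zeta$ satisfies $|\zeta-z'|\le t'$. So the distance from $\zeta$ to the center of $Q_1$ is at most a bounded multiple of $\ell(Q_1)$. Fix $m_1=m_1(S)$ so large that this forces $\zeta\in Q$.

The vertical ray from $(\zeta,\ell(Q_1))$ to $\zeta$ starts a bounded distance from the axis and is asymptotic to it. Hence it lies in the $L''$-neighborhood of $\langle\gamma\rangle x$, with $L''$ bounded. Let $Q_2$ be a descendant of $Q$ of generation $m$ which contains $\zeta$. If $Q_2$ is active, then a central segment passes within distance $3$ of each $(\zeta,t)$ with $\ell(Q_2)\le t\le\ell(Q_1)$. These points form a geodesic segment of length $(m-m_1)\log b$. So the central segment comes within distance $L''+3$ of at least $(m-m_1)(\log b)/(2L'')$ points of $\Gamma x$. For large $m=m(S)$, this contradicts Theorem \ref{thm.recurrence} with $H=\max(H_0,L''+3)$.
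\end{proof}

\begin{proposition}
\label{prop.count}
There is $\delta=\delta(S)>0$ such that, for every $j\ge0$, the square $Q_0$ has at most $2\Psi(Q_0)\,b^{(2-\delta)jm}$ active descendants of generation $jm$.
\end{proposition}

\begin{proof}
Put $\eta=b^{-2m}/12$ and $\Phi=1+\eta\Psi/B$. We claim that every square $Q\subset Q_0$ satisfies
\begin{equation}
\label{eq.contract}
b^{-2m}\sum_{Q'}\Phi(Q')\le(1-\eta)\Phi(Q),
\end{equation}
where $Q'$ runs over the active descendants of $Q$ of generation $m$.

If $\Psi(Q)\le8B$, then Lemmas \ref{lem.drift} and \ref{lem.hole} bound the left side by $(1-12\eta)+6\eta\le1-\eta$. If $\Psi(Q)>8B$, put $a=\eta\Psi(Q)/B>8\eta$. Lemma \ref{lem.drift} bounds the left side by $1+3a/4$. This is at most $(1-\eta)(1+a)$, since $\eta+\eta a\le a/4$. Thus \eqref{eq.contract} holds.

Iterate \eqref{eq.contract}, use $1\le\Phi\le2\Psi$, and define $\delta$ by $b^{-\delta m}=1-\eta$.
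\end{proof}

\section{The main theorem and its proof}
\label{sec.main}

\begin{theorem}
\label{thm.main}
For every connected orientable surface $S$ of finite type with $\chi(S)<0$, there is $\delta(S)>0$ such that every Kleinian surface group $\rho:\pi_1(S)\to\PSL(2,\CC)$ satisfies
\[
\Hdim Z(\rho)\le2-\delta(S).
\]
In fact, $Z(\rho)$ is a countable union of sets of upper box dimension at most $2-\delta(S)$.
\end{theorem}

If $\rho$ has no ending lamination, then $Z(\rho)$ is countable by Theorem \ref{thm.Mj}. So assume that it has one. By Theorem \ref{thm.density}, there are quasi-Fuchsian representations $\rho_n\to\rho$. Since $\rho$ is not Fuchsian, we may assume that no $\rho_n$ is. Let $Z'$ be obtained from $Z(\rho)$ by removing $\infty$ and the countably many fixed points of nontrivial elements.

\begin{lemma}
\label{lem.limit}
Each $z\in Z'$ admits a number $t(z)>0$ with the following property. If $0<t_1\le t(z)$, then, for all large $n$, some central segment of $\rho_n$ passes within distance $1$ of every point $(z,t)$ with $t_1\le t\le t(z)$.
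\end{lemma}

\begin{proof}
By Theorem \ref{thm.Mj}, $z=\kappa(\xi)=\kappa(\xi')$ for a lifted leaf $\xi\xi'$ of an ending lamination. Infinitely many simple closed geodesics cross this lamination, and by minimality they cross every leaf. So there is $g\in\pi_1(S)$, representing a simple closed curve, whose axis in $\tilde S$ crosses $\xi\xi'$ and for which $\rho(g)$ is loxodromic. Let $\omega\in S^1$ be an endpoint of that axis.

Approximating a transverse measure on the lamination by weighted simple closed curves, we find elements $g_k$ representing simple closed curves whose axes $\xi_k\xi_k'$ converge to $\xi\xi'$. For large $k$, these axes cross the axis of $g$, and $\rho(g_k)$ is loxodromic. Its fixed points are $\kappa(\xi_k)$ and $\kappa(\xi_k')$, and both tend to $z$.

For $\rho_n$, take the sweepout given by Proposition \ref{prop.sweepout} for the curves of $g$ and $g_k$, and consider the track of $\tau=(\xi_k,\xi_k',\omega)$. In any hyperbolic metric, the center of $\tau$ is within distance $1$ of all three sides. One side is the axis of $g_k$, and the axis of $g$ separates the other two. So the center is within distance $1$ of both axes. The two pleated surfaces therefore give a central segment $[p,q]$, with $p$ within distance $1$ of the axis of $\rho_n(g)$ and $q$ within distance $1$ of the axis of $\rho_n(g_k)$.

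Since $\rho(g)$ does not fix $z$, there is $r>0$, independent of $k$, such that $p$ is outside the Euclidean half-ball of radius $r$ about $z$ for all large $n$. Put $t(z)=r/100$. Given $t_1$, we can fix $k$ so that $q$ is inside the half-ball of radius $t_1/100$ about $z$ for all large $n$. For $t_1\le t\le t(z)$, the segment $[p,q]$ then crosses the two hemispheres about $z$ of radii $100t$ and $t/100$. Hence it passes within distance $1$ of $(z,t)$, the midpoint of their common perpendicular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
The set $Z'$ is the union of the countably many sets
\[
Z'(Q_0)=\{z\in Z'\cap Q_0\mid t(z)\ge\ell(Q_0)\},
\]
where $Q_0$ is a square. Fix $Q_0$, and write $\Psi_n$ for the function $\Psi$ of $\rho_n$. Two fixed noncommuting elements of $\pi_1(S)$ move $x_{Q_0}$, under $\rho_n$, by at most some $D$ independent of $n$. If the depth of $x_{Q_0}$ for $\rho_n$ exceeded $D$, both would stabilize the thin component containing it, which is impossible. So $\Psi_n(Q_0)\le e^D$.

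Fix $j$, and select a point of $Z'(Q_0)$ in each descendant of generation $jm$ which meets $Z'(Q_0)$. Lemma \ref{lem.limit}, applied to these finitely many points, shows that all these descendants are active for $\rho_n$ when $n$ is large. By Proposition \ref{prop.count}, there are at most $2e^Db^{(2-\delta)jm}$ of them. They cover $Z'(Q_0)$ and have side $b^{-jm}\ell(Q_0)$. As $j$ is arbitrary, the upper box dimension of $Z'(Q_0)$ is at most $2-\delta$.
\end{proof}

\begin{corollary}
\label{cor.cut}
Let $\Gamma$ be a finitely generated Kleinian group with connected limit set $\Lambda$. Then the set of cut points of $\Lambda$ has Hausdorff dimension less than $2$. If $\Gamma$ is torsion-free and has $n$ generators, then this dimension is at most $2-\delta_n$, where $\delta_n>0$ depends only on $n$.
\end{corollary}

\begin{proof}
We may assume that $\Gamma$ is nonelementary and, by Selberg's lemma, torsion-free. Each of the countably many components $\Omega$ of $\hat\CC-\Lambda$ is simply connected. By Ahlfors' finiteness theorem \cite{Ahlfors}, its stabilizer is a Kleinian surface group with limit set $\partial\Omega$. By Bers' area inequality \cite{Bers}, the corresponding surface has $|\chi|\le2(n-1)$, which leaves finitely many topological types. It therefore suffices to show that each cut point $z$ of $\Lambda$ is a multiple point for one of these stabilizers.

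Put $z=\infty$, and write $\Lambda-\{\infty\}$ as the disjoint union of nonempty closed subsets $Y_1,Y_2$ of $\CC$. Suppose that no $\partial\Omega$ meets both. Adjoin to $Y_i$ all the components $\Omega$ whose frontier meets $Y_i$. The two resulting sets partition $\CC$. They are open, because a component meeting a small disk about a point of $Y_i$ has a frontier point in that disk. This contradicts the connectedness of $\CC$.

So $\partial\Omega-\{z\}$ is disconnected for some $\Omega$. This set is $\kappa(S^1-\kappa^{-1}(z))$, where $\kappa$ is the Cannon-Thurston map of the stabilizer of $\Omega$. Hence $\kappa^{-1}(z)$ has at least two points.
\end{proof}

\begin{corollary}
\label{cor.tiles}
{\normalfont(1)} If $\rho$ is a Kleinian surface group with limit set $\hat\CC$, then the frontier of $\kappa(I)$ has Hausdorff dimension at most $2-\delta(S)$ for every closed arc $I\subset S^1$.

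{\normalfont(2)} There is $d_0<2$ such that, for every hyperbolic once-punctured-torus bundle, the $1$-skeleton of the Cannon-Dicks tessellation has Hausdorff dimension at most $d_0$.
\end{corollary}

\begin{proof}
(1) The frontier lies in both $\kappa(I)$ and the image of the complementary closed arc. Apart from the images of the two endpoints, it therefore lies in $Z(\rho)$.

(2) The $1$-skeleton is a union of curves indexed by $\ZZ$, and the closed regions between consecutive curves are the images under $\kappa$ of disjoint open arcs (\cite[Proposition 7.7]{CD}; see also \cite[Section 7]{DS}). Each curve lies in two of these regions, and hence in $Z(\rho)$.
\end{proof}

\begin{remark}
The constant $\delta(S)$ is not explicit, since Lemmas \ref{lem.thin}(3) and \ref{lem.dense} were proved by compactness. The degree of the polynomial in Proposition \ref{prop.growth} grows with $|\chi(S)|$, and the argument does not decide whether $\delta$ can be chosen independently of $S$.
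\end{remark}

\begin{thebibliography}{99}

\bibitem{Ahlfors} L. V. Ahlfors, \textit{Finitely generated Kleinian groups}, Amer. J. Math. \textbf{86} (1964).

\bibitem{Bers} L. Bers, \textit{Inequalities for finitely generated Kleinian groups}, J. Analyse Math. \textbf{18} (1967).

\bibitem{BJ} C. J. Bishop and P. W. Jones, \textit{Hausdorff dimension and Kleinian groups}, Acta Math. \textbf{179} (1997).

\bibitem{Bowditch} B. H. Bowditch, \textit{Hausdorff dimension and dendritic limit sets}, Math. Ann. \textbf{332} (2005).

\bibitem{BCM} J. F. Brock, R. D. Canary and Y. N. Minsky, \textit{The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. \textbf{176} (2012).

\bibitem{CL} D. Calegari and I. Loukidou, \textit{CaTherine wheels}, arXiv:2604.24619.

\bibitem{Canary} R. D. Canary, \textit{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology \textbf{35} (1996).

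\bibitem{CEG} R. D. Canary, D. B. A. Epstein and P. Green, \textit{Notes on notes of Thurston}, London Math. Soc. Lecture Note Ser. \textbf{111}, 1987.

\bibitem{CD} J. W. Cannon and W. Dicks, \textit{On hyperbolic once-punctured-torus bundles II: fractal tessellations of the plane}, Geom. Dedicata \textbf{123} (2006).

\bibitem{CT} J. W. Cannon and W. P. Thurston, \textit{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007).

\bibitem{DP} W. Dicks and J. Porti, \textit{On the Hausdorff dimension of the Gieseking fractal}, Topology Appl. \textbf{126} (2002).

\bibitem{DS} W. Dicks and M. Sakuma, \textit{On hyperbolic once-punctured-torus bundles III: Comparing two tessellations of the complex plane}, arXiv:0811.1678.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, \textit{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

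\bibitem{Floyd} W. J. Floyd, \textit{Group completions and limit sets of Kleinian groups}, Invent. Math. \textbf{57} (1980).

\bibitem{FS} D. Futer and S. Schleimer, \textit{Cusp geometry of fibered 3-manifolds}, Amer. J. Math. \textbf{136} (2014).

\bibitem{GP} V. Gerasimov and L. Potyagailo, \textit{Quasiconvexity in relatively hyperbolic groups}, J. Reine Angew. Math. \textbf{710} (2016).

\bibitem{Hatcher} A. Hatcher, \textit{On triangulations of surfaces}, Topology Appl. \textbf{40} (1991).

\bibitem{JK} T. J\o rgensen and P. Klein, \textit{Algebraic convergence of finitely generated Kleinian groups}, Quart. J. Math. Oxford \textbf{33} (1982).

\bibitem{Mj1} M. Mj, \textit{Cannon-Thurston maps for surface groups}, Ann. of Math. \textbf{179} (2014).

\bibitem{Mj2} M. Mj, \textit{Ending laminations and Cannon-Thurston maps}, with an appendix by S. Das and M. Mj, Geom. Funct. Anal. \textbf{24} (2014).

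\bibitem{Mj3} M. Mj, \textit{Cannon-Thurston maps for Kleinian groups}, Forum Math. Pi \textbf{5} (2017).

\bibitem{MO} M. Mj and K. Ohshika, \textit{Discontinuous motions of limit sets}, arXiv:1704.00269.

\bibitem{Mosher} L. Mosher, \textit{Hyperbolic extensions of groups}, J. Pure Appl. Algebra \textbf{110} (1996).

\bibitem{Parsons} T. D. Parsons, \textit{Pursuit-evasion in a graph}, Lecture Notes in Math. \textbf{642}, Springer, 1978.

\bibitem{Penner} R. C. Penner, \textit{The decorated Teichm\"uller space of punctured surfaces}, Comm. Math. Phys. \textbf{113} (1987).

\bibitem{Tholozan} N. Tholozan, \textit{Dominating surface group representations and deforming closed anti-de Sitter 3-manifolds}, Geom. Topol. \textbf{21} (2017); numbering as in arXiv:1403.7479.

\bibitem{Valentine} F. A. Valentine, \textit{Contractions in non-Euclidean spaces}, Bull. Amer. Math. Soc. \textbf{50} (1944).

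\end{thebibliography}

\end{document}
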